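\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\fin}{\hspace*{\fill}$\square$\medskip}

\begin{document}

\title{On Markov's inequality in spaces of finite cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $1\leq p<\infty$ the Laplacian of the discrete cube has
$L_p$-norm $O(d^{2-\varepsilon})$ on $X$-valued polynomials of degree $d$, for
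some $\varepsilon>0$, if and only if the Banach space $X$ has finite cotype.
This solves a problem of Eskenazis and Ivanisvili. As a consequence, the total
$L_1$-influence of a bounded polynomial of degree $d$ is $O(d^{2-\varepsilon})$.
\end{abstract}

\maketitle

\section*{Introduction}

On polynomials of degree $d$, the Laplacian $\Delta$ of the cube
$\Omega_n=\{-1,1\}^n$ has $L_2$-norm $d$. For functions with values in an
arbitrary Banach space $X$, Markov's inequality on an interval gives
$$
\|\Delta f\|_{L_p(\Omega_n;X)}\leq d^2\,\|f\|_{L_p(\Omega_n;X)},
$$
see \cite[Lemma 5.4]{FHKL} and \cite[Theorem 4]{EI}. Eskenazis and Ivanisvili
showed that the exponent can be lowered when $X$ is $K$-convex and $1<p<\infty$
\cite[Theorem 8]{EI}. They also showed that if $d^2$ can be replaced by a smaller
number for a single $d$ and all $n$, then $X$ has finite cotype
\cite[Theorem 5]{EI}. Spaces such as $\ell_1$ lie between these two results, and
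they asked whether finite cotype alone implies a bound $o(d^2)$, even for $p=2$
\cite[Section 1.2.3]{EI}. We prove that it does, with a power saving.

\begin{ltheorem}\label{thmA}
For a Banach space $X$ and $1\leq p<\infty$, the following are equivalent:
\begin{itemize}
\item[(1)] $X$ has finite cotype.
\item[(2)] There are $\varepsilon,C>0$ such that, for all $n$ and $d$, every
$f:\Omega_n\to X$ of degree at most $d$ satisfies
$$
\|\Delta f\|_{L_p(\Omega_n;X)}\leq C d^{2-\varepsilon}\|f\|_{L_p(\Omega_n;X)}.
$$
\item[(3)] The same holds with some $o(d^2)$ in place of $Cd^{2-\varepsilon}$.
\end{itemize}
\end{ltheorem}

The implication $(3)\Rightarrow(1)$ is the result of \cite{EI} quoted above, so
our task is $(1)\Rightarrow(2)$. It applies to all commutative and noncommutative
$L_1$ spaces. For $p>1$, recent progress on such inequalities can be found in
\cite{DD,Ko,CCLZ}. To our knowledge, however, nothing better than $d^2$ was known
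for any space which is not $K$-convex, nor for scalar functions when $p=1$. In
the last section we use the case $X=\ell_1$ to lower the exponent in the bound
$d^2$ of \cite{FHKL} for the total $L_1$-influence of a bounded polynomial.

The proof in the $K$-convex case rests on Pisier's theorem \cite{P} that the heat
semigroup is bounded on a sector. This is false for every other space. We show
instead that on a sector of angle $\phi$ the logarithm of the norm is at most of
order $\phi^{4/3}$ times a local quantity. That quantity is controlled in turn by
the backward heat flow. Since opening the sector gains a term of order $\phi$ in
the maximum principle, the estimate closes for small $\phi$.

For lattices, the local quantity resembles one in the work of Conde-Alonso, Parcet and Ricard
\cite{CPR}. They transfer a spectral gap from $L_2$ to $L_p$ by conjugating a
conditional expectation with a Mazur map and interpolating with $L_1$, and the
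gap they obtain is of order $p-1$ as $p\to1$. In Section \ref{sec2} we apply a similar
conjugation to conditional expectations over random sets of coordinates. Together with
Section \ref{sec3}, this proves Theorem \ref{thmA} for lattices and is all we need
for influences. A general Banach space has no Mazur maps, and Section \ref{sec4}
obtains the same two estimates directly from cotype.

Several tools are borrowed. The representation \eqref{eq:avg} comes from
\cite{P}, and the use of polynomial inequalities in the noise parameter comes from
\cite{FHKL,EI}. Section \ref{sec4} uses decoupling (see \cite{Kw}) and Riesz
products.

\section{Walsh polynomials and localization}\label{sec1}

Banach spaces are complex; real ones can be complexified. We identify
$f=\sum_A\widehat f(A)\prod_{i\in A}x_i$ with its multilinear extension to
$\mathbb{C}^n$. Given $S\subset[n]$ and $z=(z_i)_{i\in S}$, the function $T_z^Sf$
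is obtained by replacing $x_i$ with $z_ix_i$ for $i\in S$. A scalar $z$ stands for
a constant family, and we write
$$
T_z=T_z^{[n]},\qquad \E_S=T_0^S,\qquad T^S_zf=\sum_{j\geq0}z^jf_{S,j}.
$$
Thus $\E_S$ averages over the variables in $S$, $e^{-t\Delta}=T_{e^{-t}}$, and
$\Delta f$ is the derivative of $T_zf$ at $z=1$. If all the $z_i$ lie in $[-1,1]$,
then $T_z^S$ is an average of translations, hence a contraction on
$L_p(\Omega_n;X)$. A random set of density $t$ contains each point independently
with probability $t$. For such a set $S\subset[n]$,
\begin{equation}\label{eq:avg}
T_{1-t+t\zeta}=\bE\, T^S_\zeta\qquad(\zeta\in\mathbb{C}).
\end{equation}

The exponent $p$ can be changed at will. Indeed, $F(x)=f(x\,\cdot)$ takes values
in $X'=L_p([0,1];X)$ and has the same degree as $f$. For every $q$,
\begin{equation}\label{eq:trans}
\|T_zF\|_{L_q(\Omega_n;X')}=\|T_zf\|_{L_p(\Omega_n;X)}.
\end{equation}
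If $X$ has finite cotype or is a lattice, the same is true of $X'$. From now on we
fix $2\leq q<\infty$ and write $\|\cdot\|$ for the norm of $L_q(\Omega_n;X)$. For a
random function $g$ we put $\tn{g}=(\bE\|g\|^q)^{1/q}$.

\begin{lemma}\label{poly}
Let $\varphi(z)=\sum_jc_jz^j$ be a polynomial with values in a Banach space,
bounded by $1$ on $[-1,1]$, and let $M\geq1$.
\begin{itemize}
\item[a)] If $\deg\varphi\leq M$, then $\|\varphi(z)\|\leq e^{M|z|}$ and
$\|c_j\|\leq(eM/j)^j$ for $j\geq1$.
\item[b)] If $\|c_j\|\leq2^{-j}$ for $j>M$, then $\|c_j\|\leq2(eM/j)^j$ for
$1\leq j\leq M$, and
$$
\sum_{j\leq M}\rho^j\|c_j\|\leq2e^{3\rho M}\qquad(\rho>0).
$$
\end{itemize}
\end{lemma}

\begin{proof}
The Bernstein--Walsh inequality gives
$\|\varphi(z)\|\leq(|z|+\sqrt{1+|z|^2})^M\leq e^{M|z|}$. Cauchy's estimate on the
circle of radius $j/M$ completes a). For b), apply a) to the truncation of
$\varphi$ at degree $M$, which is bounded by $2$ on $[-1,1]$, and use $j^j\geq j!$.
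\end{proof}

The following definition collects the estimates that we need.

\begin{defi}\label{loc}
We say that $X$ localizes at $q$ if there are a constant $C_0\geq2$ and, for all
$n$ and $S\subset[n]$, norms $\N_S$ on $L_q(\Omega_n;X)$ with these properties:
\begin{itemize}
\item[i)] $\|h\|\leq\N_S(h)\leq C_0^d\|h\|$ if $h$ has degree at most $d$, where
$d\geq1$. Moreover $\N_S(\E_Uh)=\N_{S\setminus U}(\E_Uh)$ for all $U\subset[n]$.
\item[ii)] If $\zeta\in\mathbb{C}$ and $\vartheta=C_0|\zeta|^{4/3}\leq1$, then
$$
\|T_\zeta^Sh\|\leq C_0\|h\|^{1-\vartheta}\N_S(h)^\vartheta.
$$
\item[iii)] If $V\subset S$ is random of density $\gamma$ and
$\vartheta=C_0\gamma^{7/8}\leq1$, then
$$
\bE\,\N_V(\E_{S\setminus V}h)\leq C_0\|h\|^{1-\vartheta}\N_S(h)^\vartheta.
$$
\end{itemize}
\end{defi}

Since $\|h\|\leq\N_S(h)$, these inequalities persist when $\vartheta$ or $C_0$ is
increased. So it is enough to check ii) and iii) for small $\zeta$ and $\gamma$.
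What matters about the exponents is that $4/3>1$ and $7/8>1/2$.

\section{Finite concavity implies localization}\label{sec2}

A Banach lattice of finite cotype is $q$-concave for some $2\leq q<\infty$. After
an equivalent renorming the concavity constant is $1$, that is,
$\sum_i\|v_i\|_X^q\leq\|(\sum_i|v_i|^q)^{1/q}\|_X^q$. Homogeneous inequalities
between scalars hold in any lattice, and
$\|u^{1-\vartheta}v^\vartheta\|_X\leq\|u\|_X^{1-\vartheta}\|v\|_X^\vartheta$ for
$u,v\geq0$. For these facts see \cite[Sections 1.d and 1.f]{LT}. Conjugating $\E_S$
with the Mazur map $h\mapsto|h|^r$, we define
$$
\M^r_Sh=(\E_S|h|^r)^{1/r}.
$$

\begin{thm}\label{lattice}
A Banach lattice which is $q$-concave with constant $1$ localizes at $q$, with
$\N_S(h)=\|\M_S^qh\|$.
\end{thm}

We begin with a scalar inequality.

\begin{lemma}\label{hyper}
There is $c=c(q)\in(0,1]$ with the following property. Let $1<r\leq2$ and let
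$(\eta_i)_{i\in S}$ be independent copies of a complex random variable $\eta_0$
with $|\eta_0|\leq1$ and $\bE|\eta_0|^2\leq c(r-1)$. Then every scalar $h$
satisfies
$$
\big(\bE\,\E_S|T^S_\eta h|^q\big)^{1/q}\leq\M^r_Sh.
$$
\end{lemma}

\begin{proof}
As $r\leq q$, Minkowski's inequality reduces the claim to one variable,
$h=a+bx$. The two-point inequality of Bonami \cite{B} gives
$$
\|h\|_r^2\geq|a|^2+(r-1)|b|^2.
$$
Choose $C_q$ with $\frac12(|1+w|^q+|1-w|^q)\leq1+C_q|w|^2$ for all complex
$|w|\leq2$, and put $c=\min(1/C_q,2^{-q})$. If $|b|\leq2|a|$, we may take $a=1$.
Then
$$
\bE|1+\eta_0bx|^q\leq1+(r-1)|b|^2\leq\|h\|_r^q.
$$
If $|b|>2|a|$, then $\|\eta_0\|_q\leq\frac12$ yields
$\|a+\eta_0bx\|_q\leq|b|\leq\|h\|_r$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{lattice}.}
Let $\eta_0$ take finitely many values in the unit disc, and assume that
$\vartheta=\frac2c\bE|\eta_0|^2\in(0,\frac12]$. Define $r$ by
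$1/r=1-\vartheta+\vartheta/q$. Then $\vartheta/2\leq r-1\leq1$, so Lemma
\ref{hyper} applies. We use the $q$-concavity of $L_q(\Omega_n;X)$, the lemma and
H\"older's inequality, in this order:
\begin{equation}\label{eq:lat}
\big(\bE\,\N_S(T_\eta^Sh)^q\big)^{1/q}\leq\|\M^r_Sh\|
\leq\|\M^1_Sh\|^{1-\vartheta}\|\M^q_Sh\|^\vartheta
\leq\|h\|^{1-\vartheta}\N_S(h)^\vartheta.
\end{equation}
Concavity also gives $\|h\|\leq\N_S(h)$, and the identity in i) is clear. Now ii)
follows from \eqref{eq:lat} with $\eta_i=\zeta$, and iii) follows with
$\eta_i=1_V(i)$.

For the upper bound in i), take $\eta_i=\zeta=\sqrt c/2$, so that
$\vartheta=\frac12$. The norm $\N_S$ is translation invariant. Lemma \ref{poly}
applied to $z\mapsto T^S_zT^S_\zeta h$ at $z=1/\zeta$ therefore gives
$$
\N_S(h)\leq e^{d/\zeta}\N_S(T_\zeta^Sh)\leq e^{d/\zeta}\|h\|^{1/2}\N_S(h)^{1/2}.
$$
Hence $\N_S(h)\leq e^{2d/\zeta}\|h\|$.\fin

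\begin{rk}{\rm
The factor $r-1$ in Bonami's inequality plays the role of the gap of order $p-1$ in
\cite[Theorem 2.1]{CPR}. It is the reason why $\vartheta$ is quadratic in $\zeta$.}
\end{rk}

\section{Localization implies a subquadratic bound}\label{sec3}

For an arbitrary Banach space, the estimate below holds with $\alpha=\frac12$.

\begin{thm}\label{loop}
If $X$ localizes at $q$, there are $\alpha>\frac12$ and $C$, depending only on
$C_0$, such that every $f$ of degree at most $d\geq1$ satisfies
$$
\|T_zf\|\leq\exp\big(C(1+d|z-1|^\alpha)\big)\|f\|\qquad(|z-1|\leq1).
$$
\end{thm}

Fix $f$ with $\|f\|=1$ and $\alpha\in[\frac12,\frac34]$. Put
$$
u(z)=\log\|T_zf\|,\qquad\omega(t)=1+dt^\alpha,\qquad
\Lambda=\sup_{|w|\leq1}\frac{u(1+w)}{\omega(|w|)}.
$$
The function $u$ is subharmonic and $0\leq\Lambda<\infty$. In this section the
constants depend only on $C_0$, and in particular not on $\alpha$. Let $N_s(h)$
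denote the mean of $\N_S(h)$ over a random set $S\subset[n]$ of density $s$.

\begin{lemma}\label{scales}
For $0<s\leq1$ we have $\log N_s(f)\leq C(\Lambda+1)\omega(s)$.
\end{lemma}

\begin{proof}
For $s>\frac12$ this follows from i), so let $s\leq\frac12$. Fix $R>1$ so large
that $\vartheta=C_0R^{-7/8}$ satisfies $\vartheta R^{3/4}\leq\frac12$. Put
$s_j=R^js$ and let $J$ be the last index with $s_J\leq\frac12$. For
$0\leq j\leq J$ define
$$
\rho_j=\frac{1-s}{1-s_j}\in[1,1+2s_j],\qquad f_j=T_{\rho_j}f,\qquad
n_j=\log N_{s_j}(f_j).
$$

Let $j<J$. Then $f_j=T_{1-t}f_{j+1}$, where $1-t=(1-s_{j+1})/(1-s_j)$. Take
independent random sets $S$ and $U$ of densities $s_j$ and $t$. Their union $S'$
has density $s_{j+1}$. Given $S'$, the set $V=S\setminus U$ is a random subset of
$S'$ of density at most $1/R$. By \eqref{eq:avg}, i), iii) and Jensen's inequality,
$$
N_{s_j}(f_j)\leq\bE\,\N_S(\E_Uf_{j+1})=\bE\,\N_V(\E_{S'\setminus V}f_{j+1})
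\leq C_0\|f_{j+1}\|^{1-\vartheta}N_{s_{j+1}}(f_{j+1})^\vartheta.
$$

Put $b_j=R^{3j/4}(\Lambda+1)\omega(s)$. Since
$u(\rho_j)\leq\Lambda\omega(2s_j)\leq2b_j$, we obtain
$n_j\leq Cb_j+\vartheta n_{j+1}$. At the last index, $Rs_J>\frac12$ and i) give
$$
n_J\leq u(\rho_J)+d\log C_0\leq Cb_J.
$$
Therefore $n_0\leq C\sum_{j\leq J}\vartheta^jb_j\leq2Cb_0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{loop}.}
Let $\phi>0$ be small and take $\alpha=\frac12+\frac\phi{4\pi}$. Consider first
$w=-t+it\theta$ with $0<t\leq1$ and $|\theta|\leq\tan\phi$. By \eqref{eq:avg}, ii)
and Jensen's inequality,
$$
\|T_{1+w}f\|\leq\bE\|T^S_{i\theta}f\|\leq C_0N_t(f)^{C_0|\theta|^{4/3}},
$$
where $S$ has density $t$. By Lemma \ref{scales}, in the sector
$|\arg(-w)|\leq\phi$, $|w|\leq1$ we have
\begin{equation}\label{eq:sector}
u(1+w)\leq\log C_0+C_1\phi^{4/3}(\Lambda+1)\omega(|w|).
\end{equation}

The rest of the disc is $D=\{0<|w|<1,\ |\arg w|<\pi-\phi\}$. There the function
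$H(w)=1+d\,\mathrm{Re}\,w^\alpha$ is harmonic. Since
$\alpha(\pi-\phi)\leq\frac\pi2-\frac\phi4$,
$$
\frac\phi8\,\omega(|w|)\leq H(w)\leq\omega(|w|)\qquad(w\in\overline D).
$$
On $|w|=1$, Lemma \ref{poly} gives $u(1+w)\leq2d$. Together with
\eqref{eq:sector}, this shows that $u(1+w)\leq AH(w)$ on $\partial D$, where
$$
A=\frac8\phi\Big(C_1\phi^{4/3}(\Lambda+1)+\log C_0+2\Big).
$$
The maximum principle extends this bound to $D$. Hence
$u(1+w)\leq A\omega(|w|)$ on the whole disc, which means that $\Lambda\leq A$. We
now fix $\phi$ with $8C_1\phi^{1/3}\leq\frac12$. As $\Lambda$ is finite, we
conclude that $\Lambda\leq1+16(\log C_0+2)/\phi$.\fin

\section{Finite cotype implies localization}\label{sec4}

Assume that $X$ has cotype $q_0<q$. There is $\kappa\geq1$ such that, for all
$v_i\in X$ and all independent copies $\xi_i$ of a symmetric real random variable,
\begin{align}
\Big(\sum_i\|v_i\|_X^q\Big)^{1/q}&\leq\kappa\Big\|\sum_ix_iv_i\Big\|,
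\label{eq:cot}\\
\Big(\bE\Big\|\sum_i\xi_iv_i\Big\|_X^q\Big)^{1/q}&\leq
\kappa\|\xi_1\|_q\Big\|\sum_ix_iv_i\Big\|.\label{eq:MP}
\end{align}
The second inequality is due to Maurey and Pisier \cite{MP}; see also
\cite[Proposition 9.14]{LeT}. By Fubini's theorem, both hold with the same constant
when the $v_i$ belong to an $X$-valued $L_q$ space.

\begin{thm}\label{cotype}
The space $X$ localizes at $q$, with $\N_S(h)=\sum_{j\geq0}3^j\|h_{S,j}\|$.
\end{thm}

We fix $S$ and abbreviate $h_j=h_{S,j}$ and $h[V]=\E_{S\setminus V}h$. For
$B\subset S$, let
$$
O_B=\tfrac12(1-T^B_{-1}),\qquad P_B=\tfrac12(1+T^B_{-1})
$$
be the contractive projections onto the odd and even parts in the variables of
$B$. Suppose that $V$ is split into blocks $B_1,\dots,B_j$, each point choosing its
block uniformly and independently. A monomial of degree $j$ in $V$ is odd in every
block exactly when it has one variable in each. Averaging over the partition, we
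get the decoupling identity
\begin{equation}\label{eq:dec}
\bE\,O_{B_1}\cdots O_{B_j}g_{V,j}=\frac{j!}{j^j}\,g_{V,j},\qquad
\frac{j!}{j^j}\geq e^{-j}.
\end{equation}
The proof of Theorem \ref{cotype} relies on two lemmas, of which the second is the
main one. From here on, constants depend only on $q$ and $\kappa$.

\begin{lemma}\label{small}
Let $(\eta_i)_{i\in S}$ be independent copies of a bounded real random variable
$\eta_0$. Then $\tn{T^S_\eta h_j}\leq(e\kappa\|\eta_0\|_q)^j\|h_j\|$.
\end{lemma}

\begin{proof}
For a fixed partition of $S$, the function $O_{B_1}\cdots O_{B_j}h_j$ is linear in
each block and has norm at most $\|h_j\|$. Apply \eqref{eq:MP} with
$\xi_i=\eta_ix_i$ to one block at a time, and then use \eqref{eq:dec}.
\end{proof}

\begin{lemma}\label{main}
Put $\delta=1/(16q)$. Assume that $\|h\|\leq1$ and $\N_S(h)\leq e^M$ with $M\geq1$.
If $V\subset S$ is random of density $\gamma\in(0,1]$, then
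$$
\tn{h_j[V]}\leq(e\gamma^{-\delta})^j\qquad\mbox{for all }j\geq C(\gamma M+1).
$$
\end{lemma}

\begin{proof}
Fix an integer $k\geq2q/\delta$. Let $K$ be a large integer, to be chosen in terms
of $q$ and $\kappa$, and put $\lambda=3KM$. When we take disjoint random subsets of
$S$ with given densities, each point chooses independently to which of them, if
any, it belongs. For disjoint random sets $V,W$ of densities $v,b$, define
$$
A_j(v,b)=\tn{h[V\cup W]_{V,j}}.
$$
This increases with $v$ and $b$, because conditional expectations are contractive.
Put
$$
A_j=\sup\big\{A_j(v,b):\ v\leq j/\lambda,\ b\leq2Kj/\lambda,\ v+b\leq1\big\},
\qquad L_j=e\max(1,\lambda/j)^\delta.
$$
The lemma follows from the claim that
\begin{equation}\label{eq:claim}
A_j\leq L_j^j\qquad(j\geq k).
\end{equation}
By Lemma \ref{poly}, $\|(h_l)_{V,j}\|\leq(el/j)^j\|h_l\|\leq e^l\|h_l\|$. So
$A_j\leq\N_S(h)\leq e^M$, which proves \eqref{eq:claim} for $j\geq M$. We proceed
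by downward induction. Let $k\leq j<M$ and assume \eqref{eq:claim} for all larger
indices. By monotonicity, $A_j=A_j(j/\lambda,2Kj/\lambda)$.

\smallskip\noindent{\bf Step 1. A bounded polynomial.}
Write $j=ki+r$ with $0\leq r<k$, so that $j\leq2ki$. Take a random set $W$ of
density $2Kj/\lambda$ and $Kki+r$ random blocks of density $1/\lambda$, all
disjoint. Their total density is at most $3Kj/\lambda\leq1$. Let $B$ be the union
of the blocks and put $g=h[B\cup W]$.

Set $r$ blocks aside, and let $O_*$ be the product of their odd projections.
Arrange the others into $Ki$ groups of $k$ blocks. For the group with index $\ell$,
let $O_\ell$ be the product of the $k$ odd projections and $P_\ell$ the product of
the $k$ even ones. For $s\in[-1,1]$, the operator $P_\ell+sO_\ell$ is a
contraction. Indeed, it is the average of the sign changes
$(\sigma_1,\dots,\sigma_k)$ of these blocks against the probability density
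$1+s\sigma_1\cdots\sigma_k$.

Fix a real number $a$ with $|a|\leq1/(2L_j)$, and consider
$$
\Pi(s)=O_*\prod_{\ell=1}^{Ki}(P_\ell+s_\ell O_\ell)\,T_a^Bg
=\sum_{J\subset[Ki]}c_J\prod_{\ell\in J}s_\ell.
$$
Then $\tn{\Pi(s)}\leq1$ on $[-1,1]^{Ki}$. The blocks are exchangeable, so
$\tn{c_J}$ depends only on $m=|J|$. We call it $\beta_m$.

\smallskip\noindent{\bf Step 2. Its terms of high degree are small.}
Let $|J|=m\geq4i$. Let $V_J$ be the union of the groups in $J$ and of the blocks
set aside. It consists of $\nu=km+r$ blocks, and $2j\leq\nu\leq Kj$. Since $c_J$ is
odd in each of them, only the terms $a^lg_{V_J,l}$ with $l\geq\nu$ contribute to
it, and all the other operators acting on these terms are contractions.

The set $V_J$ has density $\nu/\lambda\leq l/\lambda$. The remaining blocks
together with $W$ have density at most $3Kj/\lambda\leq2Kl/\lambda$. Hence
$\tn{g_{V_J,l}}\leq A_l\leq L_l^l$. Also $L_l\leq L_\nu=(j/\nu)^\delta L_j$,
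because $\nu\leq\lambda$. Therefore
$$
\beta_m\leq\sum_{l\geq\nu}\Big(\frac12\Big(\frac j\nu\Big)^\delta\Big)^l
\leq\Big(\frac j\nu\Big)^{\delta\nu}\leq\Big(\frac{2i}m\Big)^{2qm}.
$$

Let $\Pi_m$ be the homogeneous part of degree $m$ of $\Pi$, and put
$D=4(2eK)^{1/(2q)}$. For $m>Di$ and any choice of signs $s$,
$$
\tn{\Pi_m(s)}\leq\binom{Ki}m\beta_m\leq(eK)^m(2/D)^{2qm}\leq2^{-m}.
$$
Lemma \ref{poly} b), applied to $z\mapsto\Pi(zs)$, now gives
$\tn{\Pi_i(s)}\leq2(eD)^i$.

\smallskip\noindent{\bf Step 3. The use of cotype.}
Divide the variables $s_\ell$ into $i$ classes of size $K$. The part of $\Pi_i$
which is odd in every class is also bounded by $2(eD)^i$. It is linear in each
class and has $K^i$ coefficients, all of norm $\beta_i$. Applying \eqref{eq:cot}
once for each class, we get
$$
K^{i/q}\beta_i\leq2(e\kappa D)^i.
$$
Since $DK^{-1/q}\to0$ as $K\to\infty$, we can fix $K$ so that
$2e\kappa DK^{-1/q}\leq2^{-20k}$. Then $\beta_i\leq2^{-10j}$.

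\smallskip\noindent{\bf Step 4. Back to $A_j$.}
Fix $J$ with $|J|=i$ and write $V=V_J$. This set consists of exactly $j$ blocks.
Let $O$ be the product of their odd projections. Averaging $c_J$ over the variables
in $B\setminus V$ gives
$$
\psi(a)=O\,T_a^Vh[V\cup W]=\sum_{l\geq j}a^l\psi_l,\qquad
\psi_l=O\,h[V\cup W]_{V,l}.
$$
By Step 3, the polynomial $z\mapsto\psi(z/(2L_j))$ is bounded by $2^{-10j}$ on
$[-1,1]$. For $l>j$ we have $\tn{\psi_l}\leq A_l\leq L_j^l$, so its coefficient of
order $l$ has norm at most $2^{-l}$. Its truncation at degree $10j$ is thus bounded
by $2\cdot2^{-10j}$ on $[-1,1]$, and Lemma \ref{poly} a) yields
$$
(2L_j)^{-j}\tn{\psi_j}\leq2\cdot2^{-10j}(10e)^j.
$$
Finally, \eqref{eq:dec} applied conditionally on $V$ and $W$ gives
$$
A_j\leq e^j\tn{\psi_j}\leq2\Big(\frac{20e^2}{1024}\Big)^jL_j^j\leq L_j^j.
$$
This completes the induction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{cotype}.}
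If $h$ has degree at most $d$, Lemma \ref{poly} gives $\N_S(h)\leq e^{3ed}\|h\|$.
The other assertions in i) are clear. For ii) and iii), normalize $\|h\|=1$ and put
$M=1+\log\N_S(h)$.

\smallskip\noindent{\bf Property iii).}
We obtain $V$ by taking a random subset of density $\gamma^{7/8}$, and then a random
subset of it of density $\gamma^{1/8}$. Apply Lemma \ref{main} to the first step,
and Lemma \ref{small} with Bernoulli variables to the second. For
$j>M_1=C(\gamma^{7/8}M+1)$ we get
$$
\tn{h_j[V]}\leq\big(e^2\kappa\gamma^{1/(8q)-\delta}\big)^j\leq6^{-j},
$$
provided that $\gamma$ is small. The polynomial $z\mapsto T_z^Sh[V]$ is bounded by
$1$ on $[-1,1]$, so Lemma \ref{poly} b) gives
$$
\bE\,\N_V(h[V])\leq\sum_j3^j\tn{h_j[V]}\leq2e^{9M_1}+1
\leq C\,\N_S(h)^{C\gamma^{7/8}}.
$$

\smallskip\noindent{\bf Property ii).}
Given a small $\zeta\neq0$, let $N$ be the largest integer with
$2e^2N^{9/8}|\zeta|\leq1$. For each $i\in S$, replace $x_i$ in $h$ by an average
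$\frac1N\sum_{\nu\leq N}y_{i,\nu}$ of new variables. This defines a multilinear
function $\widetilde h$ on a larger cube, in which
$\widetilde S=S\times[N]$ takes the place of $S$.

The average has the law of $\eta_ix_i$, with $0\leq\eta_i\leq1$ and
$\|\eta_i\|_q\leq\sqrt{q/N}$. Hence $\|\widetilde h\|\leq1$. Put
$\rho=3e\kappa\sqrt{q/N}$, which is at most $1$ for small $\zeta$. For $j>3M$ we
have $\|h_j\|\leq3^{-j}e^M\leq2^{-j}$. By Lemma \ref{small} and Lemma \ref{poly} b),
$$
\N_{\widetilde S}(\widetilde h)\leq\sum_j\rho^j\|h_j\|\leq2e^{9\rho M}+1
\leq e^{9\rho M+2}.
$$
Now let $V\subset\widetilde S$ be random of density $1/N$. Lemma \ref{main} applied
to $\widetilde h$ shows that
$$
\tn{\widetilde h_j[V]}\leq(eN^\delta)^j\qquad
\mbox{for }j>M_2=C(MN^{-3/2}+1).
$$

On the other hand, $\tn{\widetilde h_j[V]}=\tn{T^S_{\eta'}h_j}$, where the
$\eta'_i=|\frac1N\sum_\nu1_V(i,\nu)y_{i,\nu}|$ are independent and identically
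distributed. With probability at least $1/e$ this sum has exactly one nonzero term,
so $\bE\eta_i'\geq1/(eN)$. Averaging over $\eta'$, we get
$\tn{T^S_{\eta'}h_j}\geq(eN)^{-j}\|h_j\|$. Thus, for $j>M_2$,
$$
|\zeta|^j\|h_j\|\leq(e^2N^{1+\delta}|\zeta|)^j\leq2^{-j}.
$$
We apply Lemma \ref{poly} b) to $z\mapsto T^S_{|\zeta|z}h$. Since
$N^{-3/2}\leq C|\zeta|^{4/3}$, it gives
$$
\|T_\zeta^Sh\|\leq\sum_j|\zeta|^j\|h_j\|\leq2e^{3M_2}+1
\leq C\,\N_S(h)^{C|\zeta|^{4/3}}.
$$
\fin

\noindent{\bf Proof of Theorem \ref{thmA}.}
The implication $(2)\Rightarrow(3)$ is trivial, and $(3)\Rightarrow(1)$ is
\cite[Theorem 5]{EI}. Assume (1). By Theorem \ref{cotype}, the space
$X'=L_p([0,1];X)$ localizes at some $q$. For lattices one can use Theorem
\ref{lattice} instead, after renorming. Theorem \ref{loop} and \eqref{eq:trans}
then give $\alpha>\frac12$ and $C$ such that
\begin{equation}\label{eq:final}
\|T_zf\|_{L_p(\Omega_n;X)}\leq\exp\big(C(1+d|z-1|^\alpha)\big)
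\|f\|_{L_p(\Omega_n;X)}\qquad(|z-1|\leq1).
\end{equation}
Cauchy's estimate on the circle $|z-1|=d^{-1/\alpha}$ yields
$$
\|\Delta f\|_{L_p(\Omega_n;X)}\leq e^{2C}d^{1/\alpha}\|f\|_{L_p(\Omega_n;X)},
$$
and $1/\alpha<2$.\fin

\begin{rk}{\rm
Taking $z=e^t$ in \eqref{eq:final}, we get
$\|e^{-t\Delta}f\|_p\geq e^{-C(1+dt^\alpha)}\|f\|_p$ for $0\leq t\leq\log2$, with a
new $C$. For $K$-convex spaces and $1<p<\infty$, a bound of this form is
\cite[Theorem 7]{EI}.}
\end{rk}

\begin{rk}{\rm
The saving $\varepsilon$ given by the proof is small, and we do not determine the
best exponent. The value $p=\infty$ has to be excluded: by \eqref{eq:trans} it is
governed by $L_\infty$, which has no finite cotype.}
\end{rk}

\section{An illustration}

For $f:\Omega_n\to\mathbb{R}$, let $\partial_if$ be the partial derivative of its
multilinear extension and put $\mathrm{Inf}^{(1)}f=\sum_i\|\partial_if\|_1$.
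Aaronson and Ambainis \cite{AA} asked whether this is bounded by a polynomial in
the degree when $|f|\leq1$. Ba\v{c}kurs and Bavarian \cite{BB} proved the bound
$O(d^3)$, and Filmus, Hatami, Keller and Lifshitz \cite{FHKL} improved it to $d^2$.
The estimates of \cite{EI} for $L_p$-influences give no gain at $p=1$.

\begin{cor}
There are universal constants $\varepsilon,C>0$ such that every
$f:\Omega_n\to[-1,1]$ of degree at most $d$ satisfies
$\mathrm{Inf}^{(1)}f\leq Cd^{2-\varepsilon}$.
\end{cor}

\begin{proof}
The function $v=(\partial_if)_{i\leq n}$ takes values in $\ell_1$, has degree at
most $d$, and $\mathrm{Inf}^{(1)}f=\|v\|_{L_1(\Omega_n;\ell_1)}$. Let
$\rho=\cos\theta_0\in(0,1)$ and $x,s\in\Omega_n$. Then
$$
\theta\mapsto f\big(x_1\cos(\theta_0+s_1\theta),\dots,
x_n\cos(\theta_0+s_n\theta)\big)
$$
is a trigonometric polynomial of degree at most $d$, bounded by $1$. Bernstein's
inequality at $\theta=0$, with a suitable choice of $s$, gives
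$$
\|T_\rho v(x)\|_{\ell_1}=\sum_i|\partial_if(\rho x)|\leq\frac d{\sqrt{1-\rho^2}}.
$$
Take $\rho=1/(1+t)$ with $t=d^{-1/\alpha}$, where $\alpha$ comes from
\eqref{eq:final} for $X=\ell_1$ and $p=1$. Then $v=T_{1+t}T_\rho v$ and
$1-\rho^2\geq t/2$. Hence
$$
\mathrm{Inf}^{(1)}f\leq e^{2C}d\sqrt{2/t}=\sqrt2\,e^{2C}d^{1+1/(2\alpha)},
$$
and the exponent is less than $2$.
\end{proof}

\begin{rk}{\rm
The bound conjectured for this quantity is $O(d)$, see \cite{FHKL}. Our argument
does not reach it.}
\end{rk}

\end{document}
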